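\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{model*}{Model}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{thirring*}{Thirring's inequality, pointwise form}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Anderson transition on amenable groups]
{Anderson transition for random Schr\"odinger operators on amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the weakly disordered Anderson model has both pure point and absolutely continuous spectrum on a large class of amenable Cayley graphs. The class contains all those with a non-constant bounded harmonic function, and some Cayley graph of each finitely generated solvable group which is not virtually nilpotent. On lamplighter groups over $\bZ^\nu$, $\nu\ge5$, we locate the mobility edge to leading order: it is the mean of the potential. Localization follows from a pointwise form of Thirring's inequality, delocalization from a comparison of a Lyapunov exponent with an entropy.\\[1em]
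Nous montrons la coexistence de spectre purement ponctuel et de spectre absolument continu pour le mod\`ele d'Anderson \`a faible d\'esordre sur une large classe de graphes de Cayley moyennables. Pour les groupes d'allumeurs de r\'everb\`eres sur $\bZ^\nu$, $\nu\ge5$, nous d\'eterminons le seuil de mobilit\'e au premier ordre.
\end{abstract}
\maketitle

\section{Model and result}

We establish a transition from localized to extended states for the Anderson model on amenable groups of exponential growth, under a condition which involves only the graph.

Extended states are known in two kinds of homogeneous geometry. The first is negatively curved: trees \cite{Klein,AW13} and, recently, the hyperbolic square lattice \cite{BO}. The second is the lattice $\bZ^\nu$, $\nu\ge3$, treated in the preprint \cite{OpenAI}. The graphs considered here offer neither the recursive structure and spectral gap of the former nor the Fourier analysis of the latter. Localization is an issue as well, since the usual finite volume criteria lose powers of the volume, which is now exponential in the radius.

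We build on two papers: \cite{SV} for the localized regime and \cite{AW13} for the extended one. Remarks~\ref{r:SV} and~\ref{r:AW} explain what is taken from each.

\begin{model*}
Let $\Gamma$ be an amenable group of exponential growth with identity~$o$ and a finite generating set $S=S^{-1}\not\ni o$. Put $d:=\#S$. Let $|x|$ be the word length and $A$ the adjacency operator of the Cayley graph with edges $\{x,xs\}$, $s\in S$. On $\ell^2(\Gamma)$ define
\[
 H_0:=d-A,\qquad H:=H_0+V,
\]
where the $V_x$, $x\in\Gamma$, are independent and uniformly distributed on $[0,\lambda]$, $0<\lambda\le1$.
\end{model*}

The spectrum of~$H$ is almost surely $\sigma_\lambda:=\sigma(H_0)+[0,\lambda]$. By amenability it contains $[0,\lambda]$. We call a non-random Borel set $\cE\subset\mathbb R$ \emph{extended} if, almost surely,
\[
 \chi_B(H)=0\iff|B|=0\qquad\text{for all Borel sets }B\subset\cE .
\]
Thus $H$ has no singular spectrum in~$\cE$, and its absolutely continuous spectrum fills~$\cE$. The geometry enters through $\Theta:=\|H_0\|\le2d$ and
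\[
 \beta(t):=\lim_{n\to\infty}\Bigl(\sum_{s_1,\dots,s_n\in S}e^{t|s_1\cdots s_n|}\Bigr)^{1/n},\qquad t>0 .
\]
The limit exists by submultiplicativity.

\begin{theorem*}
There is $\lambda_0>0$, depending only on the graph, such that the following holds for $\lambda\le\lambda_0$.
\begin{enumerate}
\item[(a)] Almost surely, the spectrum of~$H$ in $[0,\lambda/2-\lambda^{6/5}]$ is pure point.
\item[(b)] There is an extended set of positive Lebesgue measure, provided that
\begin{equation}\label{eq:C}
 \beta(t)>d+\tfrac12\Theta(\cosh t-1)\qquad\text{for some }t>0 .
\end{equation}
\item[(c)] Let $\Gamma=\bZ_2\wr\bZ^\nu$, $\nu\ge5$, be generated by the $2\nu$ unit moves and the switch of the current lamp. Then an extended set covers $[\lambda/2+\lambda^{6/5},\lambda]$ up to a set of measure at most $e^{-1/\lambda}$.
\end{enumerate}
\end{theorem*}

In the sense given by (a) and~(c), the mobility edge of these lamplighter groups lies at $\E[V_o]+O(\lambda^{6/5})$.

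\begin{corollary*}
Condition~\eqref{eq:C} holds, so that both spectral types occur at weak disorder, in each of the following cases.
\begin{enumerate}
\item[(i)] The graph has a non-constant bounded harmonic function.
\item[(ii)] The growth rate $\lim_n\#\{x:|x|=n\}^{1/n}$ exceeds $\Theta/4$.
\item[(iii)] $\Gamma$ is any finitely generated elementary amenable group which is not virtually nilpotent, and $S$ is suitably chosen.
\end{enumerate}
\end{corollary*}

\begin{remark}
Case~(i) includes all Cayley graphs of $\bZ_2\wr\bZ^\nu$, $\nu\ge3$, see \cite{KV}. Case~(ii) includes the standard Cayley graph of $\bZ_2\wr\bZ$, which has degree three and growth rate $(1+\sqrt5)/2$. Amenability is used only to place~$0$ in the spectrum.

The result has three limitations.
\begin{itemize}
\item We do not show that the extended sets contain intervals.
\item We do not obtain extended states on every graph of exponential growth, only under~\eqref{eq:C}. On $\bZ^\nu$ the two sides of~\eqref{eq:C} are equal.
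\item We prove the threshold in~(a) to be sharp only for the graphs in~(c).
\end{itemize}
To our knowledge, extended states were not known on any amenable Cayley graph of exponential growth, and a mobility edge had not been located on any amenable Cayley graph. For trees see \cite{AW13,AL}.
\end{remark}

\begin{remark}\label{r:SV}
Schumacher and Veseli\'c \cite{SV} obtain Lifshitz tails in three moves. They add a small constant to the potential, bound the energy from below by the harmonic mean of the result with Thirring's inequality, and apply a large deviation bound to this mean. The mean is taken over a box, whose Neumann gap fixes the constant.

General groups have no suitable boxes; the resulting difficulty for the Anderson model was pointed out in \cite{AV}. Moreover, exponential growth calls for decay in~$\ell^1$, while a form bound gives decay in~$\ell^2$. We keep the three moves, but average against the free resolvent kernel and turn the harmonic mean into a positive supersolution. This reaches the mean of the potential, and (c) shows that one cannot go further. For edge localization on graphs of regular polynomial growth see \cite{SWZ}.
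\end{remark}

\begin{remark}\label{r:AW}
Aizenman and Warzel \cite{AW13} proved that rare resonances produce extended states on a tree once the Lyapunov exponent is smaller than the logarithm of the branching number. Proposition~\ref{p:criterion} is a criterion of this type for groups. Their proof is a second moment argument based on the factorization of the Green function, which fails in the presence of loops. We instead tune a long chain of sites to resonance, at a fixed non-real energy, and contradict the square summability of the Green function.

Playing a chaining bound against summability is an idea from Hutchcroft's work on critical percolation \cite{Hutchcroft}. Our Lyapunov exponent is modelled on the Green speed of \cite{BHM}. Condition~\eqref{eq:C} says that the displacement of the walk violates a bound of Carne's type \cite{Carne}. A comparison of growth and capacity as in~(ii) is known as a test for non-real $\ell^1$-spectrum, see \cite{Palma}.
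\end{remark}

\section{Proof}

For $\Lambda\subset\Gamma$ and $\im z>0$, let $G^\Lambda(x,y)=G^\Lambda(x,y;z)$ be the resolvent kernel of the compression of~$H$ to $\ell^2(\Lambda)$. It is symmetric in $x,y$. We write $G:=G^\Gamma$ and $p_j:=(A/d)^j$.

\subsection{Harmonic means and localization}
For $\theta>0$ the operator
\begin{equation}\label{eq:K}
 \Pi_\theta:=\theta(H_0+\theta)^{-1}=\frac{\theta}{d+\theta}\sum_{j\ge0}\Bigl(\frac d{d+\theta}\Bigr)^jp_j
\end{equation}
is a Markov kernel. It takes the place of the ground state projection in \cite{SV}.

\begin{thirring*}
Let $W\colon\Gamma\to(0,\infty)$ and $W^{-1}$ be bounded, and put $\psi:=\theta\,\Pi_\theta(W^{-1})$. If $\psi(x)\le1$, that is, if the harmonic mean of~$W$ seen from~$x$ is at least~$\theta$, then
\[
 \bigl((H_0+W)\psi\bigr)(x)\ge\theta\psi(x).
\]
\end{thirring*}

\begin{proof}
At~$x$ we have $(H_0+\theta)\psi=\theta^2W^{-1}\ge\theta^2W^{-1}\psi\ge(2\theta-W)\psi$.
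\end{proof}

\begin{proof}[Proof of part (a)]
All estimates are for small~$\lambda$. Put
\[
 \delta:=\lambda^{6/5},\quad\gamma:=\lambda^{1/2},\quad E_1:=\tfrac12(\lambda-\delta),\quad W:=V+\gamma,\quad\theta:=E_1+\gamma .
\]
The law of $W_x$ is symmetric about $\overline W:=\gamma+\lambda/2$. Hence
\[
 \E\frac\theta{W_x}=\E\frac{\theta\,\overline W}{\overline W^2-(W_x-\overline W)^2}
 \le\frac{1-\delta/(2\overline W)}{1-\lambda/4}\le1-\tfrac14\lambda^{7/10}.
\]
The variable $\theta/W_x$ ranges over an interval of length at most~$2\gamma$. The terms $j<\lambda^{-1/5}$ of~\eqref{eq:K} therefore contribute at most $4\lambda^{4/5}$ to $\psi(x)-\E\psi(x)$. Exponential growth implies $p_j(x,y)\le C\exp(-cj^{1/3})$, see \cite[Cor.~14.5]{Woess}. So the other terms form a kernel with row sums at most~$1$ and entries at most~$\lambda^{10}$. Hoeffding's inequality gives
\begin{equation}\label{eq:LD}
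 \Prob\{\psi(x)>1\}\le\exp(-\lambda^{-9}).
\end{equation}

Fix $E\in[0,\lambda/2-\delta]$ and set
\[
 n:=\lceil\lambda^{-2}\rceil,\qquad k:=\bigl((d+V-E)^{-1}A\bigr)^n,\qquad\tau(b):=\sum_xk(x,b).
\]
Let $B_b$ be the ball of radius~$n$ about~$b$. If $\psi\le1$ on~$B_b$, then Thirring's inequality gives, on this ball,
\[
 A\psi\le(d+V-E_1)\psi\le\Bigl(1-\frac\delta{4d}\Bigr)(d+V-E)\psi .
\]
We iterate this and use $\psi\ge1/2$ and $k(x,b)\le2k(b,x)$. The result is $\tau(b)\le4e^{-n\delta/(4d)}\le(4d)^{-2}$. By~\eqref{eq:LD} and $\#B_b\le d^{n+1}$, the event $\Omega_b:=\{\tau(b)>(4d)^{-2}\}$ thus has probability at most $q:=\exp(-\lambda^{-8})$. It depends only on the potential in~$B_b$. In any case $\tau(b)\le2^n$.

Let $s:=1-1/n$, $z=E+i\eta$, and $\Phi:=\sum_x\E|G^\Lambda(x,o)|^s$ for a finite set $\Lambda\ni o$. Iterating $G^\Lambda=(d+V-z)^{-1}(1+AG^\Lambda)$ on~$\Lambda$ yields
\[
 |G^\Lambda(x,o)|\le C_\lambda\chi_{B_o}(x)+\sum_bk(x,b)\,|G^\Lambda(b,o)| .
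\]
A column of~$k$ has at most $d^n$ non-zero entries, so $\sum_xk(x,b)^s\le d\,\tau(b)^s$. Therefore
\begin{equation}\label{eq:Phi}
 \Phi\le C_\lambda'+\tfrac14\Phi+2^nd\sum_b\E\bigl[\chi_{\Omega_b}|G^\Lambda(b,o)|^s\bigr].
\end{equation}
As in \cite{AENSS}, we resample the potential in~$B_b$ independently. With $\hat G$ the new Green function, the resolvent identity gives
\[
 |G^\Lambda(b,o)|^s\le|\hat G(b,o)|^s+\sum_{x\in B_b}|G^\Lambda(b,x)|^s|\hat G(x,o)|^s .
\]
Conditionally on the potential off $\{b,x\}$, one has $\Prob\{|G^\Lambda(b,x)|>t\}\le C/(\lambda t)$, see \cite[Ch.~8]{AW15}. Hence the average of $\chi_{\Omega_b}|G^\Lambda(b,x)|^s$ over the original potential in~$B_b$ is at most
\[
 \int_0^\infty\min\{q,C\lambda^{-1}t^{-1/s}\}\,dt\le Cn\lambda^{-1}q^{1/n}.
\]
The last term of~\eqref{eq:Phi} is thus at most $C(2d)^{n+2}n\lambda^{-1}q^{1/n}\Phi\le\Phi/4$, and $\Phi\le2C'_\lambda$.

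By Fatou's lemma the same bound holds for $\Lambda=\Gamma$. Since $(\sum_x|G(x,o)|^2)^{s/2}\le\sum_x|G(x,o)|^s$, monotone convergence gives
\[
 \lim_{\eta\downarrow0}\sum_x|G(x,o;E+i\eta)|^2<\infty\qquad\text{a.\,s.}
\]
This is the Simon--Wolff criterion \cite{SW} for pure point spectrum.
\end{proof}

\subsection{A Lyapunov exponent}
The following lemma is our substitute for the factorization of the Green function on a tree.

\begin{lemma}\label{l:green}
For $a,b,c\in\Lambda$, $\im z>0$ and $t>0$,
\begin{equation}\label{eq:triangle}
 \Prob\bigl\{|G^\Lambda(a,b)G^\Lambda(b,c)|>t\,|G^\Lambda(a,c)|\bigr\}\le8/(\lambda t).
\end{equation}
Moreover, with $C$ depending only on~$d$ and a bound for~$|z|$,
\begin{equation}\label{eq:L2}
 \bigl\|\log|G(o,y)|\bigr\|_{L^2(\Prob)}\le C(1+|y|)\log(2/\lambda).
\end{equation}
\end{lemma}

\begin{proof}
As a function of~$V_b$, the entry $G^\Lambda(a,c)$ is a quotient of affine functions, and its derivative is $-G^\Lambda(a,b)G^\Lambda(b,c)$. Unless it vanishes identically, its logarithmic derivative is a sum of at most two terms $\pm(V_b-\zeta)^{-1}$ with $\zeta$ independent of~$V_b$. This proves~\eqref{eq:triangle}.

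Call a random variable~$Y$ tame if $\|\log^+|Y|\|_{L^2}\le C\log(2/\lambda)$. Variables of the form $(V_b-\zeta)^{-1}$ are tame, in particular $G^\Lambda(b,b)$. By~\eqref{eq:triangle} with $c=a$, all $G^\Lambda(a,b)$ are tame. Hence so is
\[
 G^\Lambda(b,b)^{-1}=d+V_b-z-\sum_{a,c\sim b}G^{\Lambda\setminus\{b\}}(a,c).
\]
It remains to bound $|G(o,y)|$ from below. For $b\ne o,y$, the difference $G^\Lambda(o,y)-G^{\Lambda\setminus\{b\}}(o,y)$ is $G^\Lambda(b,b)$ times a factor independent of~$V_b$. So, if $G^{\Lambda\setminus\{b\}}(o,y)\ne0$,
\[
 G^\Lambda(o,y)=G^{\Lambda\setminus\{b\}}(o,y)\,(V_b-\zeta)\,G^\Lambda(b,b)
\]
with $\zeta$ independent of~$V_b$. The last two factors have tame inverses. Delete, one at a time, the at most $d(1+|y|)$ outer neighbours of a geodesic~$\pi$ from~$o$ to~$y$. We are left with $G^\pi(o,y)$. This is the inverse of the determinant of a tridiagonal matrix of size $1+|y|$ with bounded entries.
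\end{proof}

A \emph{path process} is a sequence $X_0=o$, $X_j=X_{j-1}\xi_j$, $j\in\bZ$, where $(\xi_j)$ is stationary, ergodic, $S$-valued and independent of~$V$, and $|X_j|\to\infty$ almost surely as $j\to\infty$. From now on $\Prob$ and~$\E$ include the path.

The shift $(\xi,V)\mapsto((\xi_{j+1})_j,(V_{\xi_1x})_x)$ preserves~$\Prob$ and is ergodic. Indeed, given the path, local functions of~$V$ near~$o$ and near~$X_j$ are independent once $|X_j|$ is large. So correlations of cylinder functions factorize in the Ces\`aro sense.

With $\Ent$ for Shannon entropy, put
\[
 h:=\lim_n\frac{\Ent(X_n)}n,\qquad g(i,j):=-\log|G(X_i,X_j;z)|,\qquad a_n(z):=\E\,g(0,n).
\]
By~\eqref{eq:triangle}, $a_{n+m}\le a_n+a_m+C_0$ with $C_0:=1+\log(8/\lambda)$. Jensen's inequality and
\begin{equation}\label{eq:ward}
 \sum_y|G(o,y;z)|^2\le(\im z)^{-2}
\end{equation}
give $2a_n(z)\ge\Ent(X_n)+2\log\im z$. Hence the \emph{Lyapunov exponent} satisfies
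\begin{equation}\label{eq:ell}
 \ell(z):=\lim_n\frac{a_n(z)}n=\inf_n\frac{a_n(z)+C_0}n\ge\frac h2 .
\end{equation}

For almost every real~$E$, all limits $G(x,y;E+i0)$ exist and are finite almost surely. By~\eqref{eq:L2} they are non-zero, and $g(i,j)$ converges in $L^1(\Prob)$. So Lemma~\ref{l:green} for $\Lambda=\Gamma$ and~\eqref{eq:ell} extend to $z=E+i0$. We write $a_n(E)$ and $\ell(E)$ for these values.

Let $P_z$ be the Poisson kernel of the upper half plane. The function $\log|G(o,y;\cdot+i\eta)|$ is subharmonic and bounded above, so it is dominated by its Poisson integral. Take expectations and let $\eta\downarrow0$. As $a_n\ge-C_0$, Fatou's lemma gives
\begin{equation}\label{eq:poisson}
 a_n(z)\ge\int a_n(E)\,P_z(dE).
\end{equation}
With~\eqref{eq:ell} we get $\ell(z)\ge\int\ell(E)\,P_z(dE)$. Therefore $\liminf_{\eta\downarrow0}\ell(E+i\eta)\ge\ell(E)$ for almost every~$E$. We fix a Borel set of full measure on which all these properties hold and call its elements \emph{regular}.

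\begin{lemma}\label{l:LLN}
Let $E$ be regular, $\ell:=\ell(E)$ and $\eps,\eps'>0$. There are $n_0$ and $\eta_0>0$ such that for $z=E+i\eta$, $0<\eta<\eta_0$,
\[
 \Prob\bigl\{\bigl|g(0,j)-\ell|j|\bigr|\le\eps|j|\text{ for all }|j|\ge n_0\bigr\}\ge1-\eps' .
\]
\end{lemma}

\begin{proof}
We make the covering proof of Kingman's theorem \cite{Steele} uniform in $\eta\in[0,1]$. By~\eqref{eq:triangle} and a union bound, the stationary variables
\[
 M_k:=\sup_{i<k<j}\bigl(g(i,j)-g(i,k)-g(k,j)-\sqrt{j-i}\,\bigr)^+
\]
have exponential tails, uniformly in~$\eta$. So $Y_k:=12+2(M_k+|g(k,k+1)|)^2$ has mean at most $C_\lambda$.

Take a partition of $[0,N]$ into $q$ intervals with integer endpoints. Merge neighbours in pairs, round after round. Each inner endpoint~$k$ disappears once, at the price of $M_k$ plus the square root of the length of the new interval. Round~$r$ has at most $2^{1-r}q$ mergers. By the Cauchy--Schwarz inequality, the square roots add up to at most $4\sqrt{qN}$.

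Now let $N\ge m^2$, and let $\mathcal J$ be a family of non-overlapping intervals in $[0,N]$ of lengths at least~$m^2$. Let $\mathcal K$ be the set of those~$k$ for which $[k,k+m]\subset[0,N]$ overlaps no member of~$\mathcal J$. Complete $\mathcal J$ to a partition, using the blocks $[k,k+m]$ with $k\in\mathcal K$ in one residue class modulo~$m$, and unit intervals. Then $q\le6N/m$. We estimate the contribution of the $M_k$ and of the unit intervals by the Cauchy--Schwarz inequality, and average over the residue classes. This gives
\begin{equation}\label{eq:cover}
 g(0,N)\le\sum_{[i,j]\in\mathcal J}g(i,j)+\frac1m\sum_{k\in\mathcal K}g(k,k+m)+\frac1{\sqrt m}\sum_{k=0}^{N-1}Y_k .
\end{equation}

For $\eta=0$ and $\mathcal J=\emptyset$, the $L^1$ ergodic theorem yields
\[
 \limsup_N\E\bigl(g(0,N)/N-\ell\bigr)^+\le\bigl(a_m(E)/m-\ell+C_\lambda m^{-1/2}\bigr)^+ .
\]
As $m$ is arbitrary, the left side vanishes. Put
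\[
 Z_k:=\bigl(g(k,k+m)/m-\ell\bigr)^++m^{-1/2}Y_k,\qquad\alpha:=\eps\eps'/6 .
\]
We can choose first~$m$ and then~$\eta_0$ so that $\E Z_0\le\alpha$ and $\ell(E+i\eta)\ge\ell-\alpha$ for $\eta<\eta_0$. Set $n_0:=m^2$. Since $\ell\ge0$, \eqref{eq:cover} implies
\begin{equation}\label{eq:cover2}
 g(0,N)-\ell N\le\sum_{[i,j]\in\mathcal J}\bigl(g(i,j)-\ell(j-i)\bigr)+\sum_{k=0}^{N-1}Z_k .
\end{equation}
Take $\mathcal J=\emptyset$. By the maximal ergodic inequality, the probability that $g(0,j)>(\ell+\eps)j$ for some $j\ge n_0$ is at most $\alpha/\eps$.

Next, let $\mathcal B$ be the set of those~$i$ with $g(i,j)<(\ell-\eps)(j-i)$ for some $j\in[i+n_0,i+n_1]$. Going from left to right, choose non-overlapping intervals $[i,j]$ of this kind such that the $[i,j)$ cover $\mathcal B\cap[0,N-n_1]$. Insert them in~\eqref{eq:cover2}, take expectations, divide by~$N$ and let $N\to\infty$. We obtain
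\[
 \eps\,\Prob\{0\in\mathcal B\}\le\ell-\ell(z)+\E Z_0\le2\alpha
\]
for every~$n_1$. Negative times are treated in the same way, with left and right exchanged.
\end{proof}

\subsection{Chains of resonances}
The self-energy $\Sigma_x(z):=V_x-G(x,x;z)^{-1}$ does not depend on~$V_x$. If $\Sigma_x(E+i0)$ lies in the real interval $(0,\lambda)$, an admissible value of~$V_x$ makes the site~$x$ resonant. We show that this cannot happen when $\ell(E)<h$.

\begin{lemma}\label{l:chain}
If $E$ is regular and $\ell(E)<h$, then $\Prob\{\Sigma_o(E+i0)\in(0,\lambda)\}=0$.
\end{lemma}

\begin{proof}
Write $\ell:=\ell(E)$ and $\Sigma^0_x:=\Sigma_x(E+i0)$. By~\eqref{eq:ell}, $\ell>0$. If the claim fails, there is $\kappa>0$ such that
\begin{equation}\label{eq:res}
 \Sigma_x^0\in[\kappa,\lambda-\kappa],\qquad|V_x-\Sigma_x^0|\ge\kappa
\end{equation}
has positive probability. Constants $c_1,c_2$ below depend only on~$\kappa$.

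\emph{Step 1: choice of the chain.}
Let $0<\eps<\min\{\ell,1\}/4$. By ergodicity there is~$k$ such that, with probability at least $1-\eps^2/2$, one of the sites $X_0,\dots,X_{k-1}$ satisfies~\eqref{eq:res}. Let $n$ be large and
\[
 w:=e^{-(\ell-2\eps)n}.
\]
For $z=E+i\eta$, call a time~$j$ \emph{good} if $x=X_j$ satisfies \eqref{eq:res} and $|\Sigma_x(z)-\Sigma_x^0|\le w/2$, and if
\begin{equation}\label{eq:good}
 \bigl|g(i,j)-\ell|i-j|\bigr|\le\eps|i-j|\qquad\text{whenever }|i-j|\ge n .
\end{equation}
By Lemma~\ref{l:LLN}, for each large~$n$ we can fix $\eta>0$ so that $[0,k)$ contains a good time with probability at least $1-\eps^2$.

Let $N:=(r+1)(n+k)$, and consider the $r$ windows $i(n+k)+[0,k)$, $1\le i\le r$. Let $\Omega$ be the event that at least $(1-\eps)r$ of them contain a good time. Markov's inequality gives $\Prob(\Omega)\ge1-\eps$. On~$\Omega$, let $J=\{j_1<\dots<j_p\}$ consist of the first good time of each such window. Put $y_0:=o$, $y_i:=X_{j_i}$ and $y_{p+1}:=X_N$.

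Define a matrix with indices $0,\dots,p+1$ by $K_{ij}:=G(y_i,y_j;z)$ for $i\ne j$, and $K_{ii}:=0$. With $R:=10/w$, \eqref{eq:good} gives for large~$n$
\begin{equation}\label{eq:Kbounds}
 \prod_{i=0}^p|K_{i,i+1}|\ge e^{-(\ell+\eps)N},\qquad
 \max_{1\le i\le p}\sum_{j=1}^p|K_{ij}|\le2\sum_{l\ge n}e^{-(\ell-\eps)l}\le\frac1{2R}.
\end{equation}
The numbers $u_i:=V_{y_i}-\Sigma_{y_i}(z)$, $1\le i\le p$, satisfy $\kappa/2\le|u_i|\le2$. In particular $|G(y_i,y_i)|\ge1/2$, so \eqref{eq:Kbounds} shows that $y_1,\dots,y_p$ are distinct.

\emph{Step 2: tuning.}
Replace $V_{y_i}$ by $v_i\in I_i:=\Sigma^0_{y_i}+[w,2w]\subset(0,\lambda)$ for $1\le i\le p$, and put
\[
 t_i:=-\frac{v_i-V_{y_i}}{1+(v_i-V_{y_i})G(y_i,y_i)}=\frac{u_i^2}{v_i-\Sigma_{y_i}(z)}-u_i .
\]
As $w/2\le|v_i-\Sigma_{y_i}(z)|\le3w$, we have $|t_i|\le R$. By the resolvent identity, the new value of $G(o,X_N;z)$ is $F_{0,p+1}(t)$, where
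\[
 F(t):=K(1-TK)^{-1},\qquad T:=\operatorname{diag}(0,t_1,\dots,t_p,0).
\]

We first study~$F$ on the closed polydisc $|t_i|\le R$. There $TK$ has spectral radius at most $1/2$ by~\eqref{eq:Kbounds}. So $F$ is holomorphic, and $Q:=\det(1-TK)$ satisfies $0<|Q|\le2^p$. By Cramer's rule, $Q$ and all $QF_{ij}$ are affine in each variable.

Let $\mu(f)$ be the mean of $\log|f|$ over the torus $|t_i|=R$. For holomorphic~$f$ one has $\mu(f)\ge\log|f(0)|$. For a function $f(t)=(a+bt)/(a'+b't)$ of one variable, Jensen's formula gives
\[
 \mu(f'/f)=\log\frac{|ba'-ab'|}{\max\{|a|,R|b|\}\max\{|a'|,R|b'|\}}\le\log\frac2R .
\]
We apply this in the variable~$t_i$ to $\partial_{t_i}F_{0,i+1}=F_{0,i}F_{i,i+1}$ and obtain
\[
 \mu(F_{0,i+1})\ge\mu(F_{0,i})+\log|K_{i,i+1}|+\log(R/2).
\]
Inductively, none of the $F_{0,i}$, $i\ge1$, vanishes identically. Since $\mu(Q)\ge0$, the polynomial $P:=QF_{0,p+1}$ satisfies
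\begin{equation}\label{eq:mahler}
 \mu(P)\ge p\log(R/2)-(\ell+\eps)N .
\end{equation}

Now let the $v_i$ be independent and uniform on~$I_i$, and write $\langle\cdot\rangle$ for the average. We have $|t_i(v)-t_i(v')|\ge\kappa^2|v-v'|/(36w^2)$. So the variance of~$t_i$ is at least a constant times~$R^2$. Together with $|t_i|\le R$ this gives
\[
 \langle|a+bt_i|^2\rangle\ge c_1(|a|^2+R^2|b|^2)\qquad(a,b\in\bC).
\]
This is an inequality between two Gram matrices, and it passes to tensor products. Hence $\langle|P|^2\rangle$ is at least $c_1^p$ times the mean of $|P|^2$ over the torus, and thus at least $c_1^pe^{2\mu(P)}$. The box $\prod_iI_i$ has probability $(w/\lambda)^p\ge w^p$. With $|Q|\le2^p$ and~\eqref{eq:mahler} we conclude that, on~$\Omega$,
\begin{equation}\label{eq:gain}
 \Psi_J\ge(c_2/w)^{(1-\eps)r}e^{-2(\ell+\eps)N}=:\rho .
\end{equation}
Here $\Psi_J$ is the average of $|G(o,X_N;z)|^2$ over the potential at the sites $X_j$, $j\in J$, and $n$ is so large that $w\le c_2$.

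\emph{Step 3: counting endpoints.}
Let $f(y):=\E|G(o,y;z)|^2$. For each fixed set of times~$J$ we have $\E[\Psi_J\mid X]=f(X_N)$. At most $(k+1)^r$ sets can occur in~\eqref{eq:gain}. So
\[
 \Prob(\Omega\mid X)\le(k+1)^rf(X_N)/\rho .
\]
Consequently $X_N$ lies in $U:=\{y:f(y)\ge\eps\rho(k+1)^{-r}\}$ with probability at least $1-2\eps$, and
\[
 \Ent(X_N)\le\log2+\log\#U+2\eps N\log d .
\]
By~\eqref{eq:ward}, $\#U\le(k+1)^r/(\eps\rho\eta^2)$. We divide by~$N$ and let $r\to\infty$ at fixed~$\eta$:
\[
 h\le2(\ell+\eps)+2\eps\log d+\frac{\log(k+1)-(1-\eps)\bigl((\ell-2\eps)n+\log c_2\bigr)}{n+k}.
\]
This bound no longer contains~$\eta$. Letting $n\to\infty$ and then $\eps\to0$ gives $h\le\ell$, a contradiction.
\end{proof}

The next lemma plays the role of Wegner's lower bound on the density of states.

\begin{lemma}\label{l:dos}
Let $E\in\sigma(H_0)+(0,\lambda)$ be regular. If $\im G(o,o;E+i0)=0$ almost surely, then $\Prob\{\Sigma_o(E+i0)\in(0,\lambda)\}>0$.
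\end{lemma}

\begin{proof}
Write $E=E_0+v$ with $E_0\in\sigma(H_0)$ and $[v-3\alpha,v+3\alpha]\subset(0,\lambda)$, $\alpha>0$. Choose a finitely supported unit vector~$\phi$ with $\|(H_0-E_0)\phi\|<\alpha$. Let $B$ consist of its support and the neighbours of its support. With positive probability $|V_x-v|<\alpha$ on~$B$, and then $\|(H-E)\phi\|<2\alpha$.

Let $G_B:=(G(x,y;E+i0))_{x,y\in B}$. Its imaginary part is positive semidefinite with zero diagonal, so $G_B$ is real symmetric. From $G_B(H-E)\phi=\phi$ we see that it has an eigenvalue of modulus larger than $1/(2\alpha)$. Therefore the real polynomial
\[
 D(V'):=\det\bigl(1+G_B\operatorname{diag}(V'_x-V_x)_{x\in B}\bigr)
\]
has a zero in the cube $(0,\lambda)^B$. It is affine in each variable, hence harmonic, and $D(V)=1$. So it takes both signs in the cube.

Pass from a generic point with $D>0$ to one with $D<0$, one coordinate at a time. This gives $x\in B$ and a non-empty open set of lines in direction~$x$ along which $D$ changes sign within the cube. If the potential on~$B$ is replaced by~$V'$ with $D(V')\ne0$, then $G(x,x;E+i0)$ becomes $\partial_xD/D$. On each of these lines, $\Sigma_x(E+i0)$ is thus the zero of~$D$ and lies in $(0,\lambda)$. Fubini's theorem and translation invariance finish the proof.
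\end{proof}

\begin{prop}\label{p:criterion}
For every path process, the set
\[
 \cE:=\{E\in\sigma(H_0)+(0,\lambda)\mid E\text{ regular},\ \ell(E)<h\}
\]
is extended.
\end{prop}

\begin{proof}
The singular part of the spectral measure of~$\delta_o$ is carried by the energies at which $|G(o,o;E+i\eta)|\to\infty$, that is, $\Sigma_o(E+i0)=V_o$. Within~$\cE$ it is therefore carried by
\[
 \mathcal N:=\{E\in\cE\mid\Sigma_o(E+i0)\in(0,\lambda)\}.
\]
This set does not depend on~$V_o$. By Lemma~\ref{l:chain} it is almost surely a Lebesgue null set. The integral of the spectral measure over $V_o\in\mathbb R$ is Lebesgue measure \cite{SW}. So $\mathcal N$ almost surely has spectral measure zero. The same holds at every site, and there is no singular spectrum in~$\cE$.

By Lemmas~\ref{l:chain} and~\ref{l:dos}, $\im G(o,o;E+i0)>0$ with positive probability for each $E\in\cE$. By ergodicity of the potential, almost surely $\im G(x,x;E+i0)>0$ for some~$x$. Fubini's theorem shows that, almost surely, this holds for almost every $E\in\cE$. Then $\chi_B(H)\ne0$ for all $B\subset\cE$ of positive measure.
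\end{proof}

\subsection{Energies with small Lyapunov exponent}
It remains to find energies in the spectrum with $\ell(E)<h$. We use twice that $A^n(o,y)$ counts the paths of length~$n$ ending at~$y$, so that
\begin{equation}\label{eq:paths}
 \E\log A^n(o,X_n)\ge\Ent(\xi_1,\dots,\xi_n)-\Ent(X_n).
\end{equation}

\begin{proof}[Proof of part (b)]
Take $t$ from~\eqref{eq:C} and put $s:=\frac12(\Theta+\lambda)(\cosh t-1)$. For small~$\lambda$ we have $\beta(t)>d+\lambda+s$.

The subadditive variational principle \cite{CFH}, applied to $t|\xi_1\cdots\xi_n|$ on the full shift $S^{\bZ}$, states that
\[
 \log\beta(t)=\sup\,(h_\xi+tv),\qquad h_\xi:=\lim_n\frac{\Ent(\xi_1,\dots,\xi_n)}n,\quad v:=\lim_n\frac{\E|X_n|}n .
\]
The supremum is over all stationary laws of~$\xi$. By ergodic decomposition it can be restricted to ergodic ones. Choose an ergodic law with
\begin{equation}\label{eq:choice}
 h_\xi+tv>\log(d+\lambda+s).
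\end{equation}
Since $h_\xi\le\log d$, we have $v>0$. By Kingman's theorem $X$ is a path process.

Suppose that the set~$\cE$ of Proposition~\ref{p:criterion} has measure zero. The set $\sigma_\lambda$ is a finite union of intervals and differs from $\sigma(H_0)+(0,\lambda)$ by finitely many points. So \eqref{eq:ell} gives $a_n(E)+C_0\ge nh$ for almost every $E\in\sigma_\lambda$.

Let $\varphi$ be the Green function of $\bC\setminus[0,\Theta+\lambda]$ with pole at infinity, extended by zero. It is continuous and subharmonic on~$\bC$, and $\varphi(-s)=t$. The function
\[
 u_n(z):=a_n(z)+C_0-nh-\varphi(z)\,\E|X_n|
\]
is superharmonic on $\bC\setminus\sigma_\lambda$ and invariant under conjugation. It tends to $+\infty$ at infinity, because $G(o,y;z)=O(|z|^{-|y|-1})$ uniformly in~$V$. It is bounded below on bounded sets by~\eqref{eq:L2} and, at real points, Fatou's lemma. By~\eqref{eq:poisson}, its lower limit at each interior point of $\sigma_\lambda\subset\mathbb R$ is non-negative. The minimum principle allows finitely many exceptional boundary points. Hence $u_n\ge0$, and at $z=-s$
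\begin{equation}\label{eq:lower}
 a_n(-s)+C_0\ge nh+t\,\E|X_n| .
\end{equation}

On the other hand, the path expansion of the resolvent at~$-s$ has positive terms. So $G(o,y;-s)\ge A^n(o,y)(d+\lambda+s)^{-n-1}$, and \eqref{eq:paths} gives
\[
 a_n(-s)\le(n+1)\log(d+\lambda+s)-\Ent(\xi_1,\dots,\xi_n)+\Ent(X_n).
\]
Combine this with~\eqref{eq:lower}, divide by~$n$ and let $n\to\infty$. The entropy~$h$ cancels, and what remains contradicts~\eqref{eq:choice}.
\end{proof}

\begin{proof}[Proof of part (c)]
Let $\lambda$ be small and put
\[
 \delta:=\lambda^{6/5},\quad\vartheta:=\frac{\sqrt\delta}{2d},\quad m:=\lceil\lambda^{-1.22}\rceil,\quad n:=\lceil\lambda^{-2.45}\rceil,\quad M:=n/\lambda .
\]
Let the $\xi_j$ be independent. The moves $\pm e_1$ get probabilities $1/d\pm\vartheta$, all other generators~$1/d$. This defines a path process with
\[
 \Ent(\xi_1)\ge\log d-2d\vartheta^2=\log d-\delta/(2d).
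\]

We first compare $\Ent(X_n)$ with~$nh$. Consider the hyperplane orthogonal to~$e_1$ through the position of the lamplighter at time~$n$. By Hoeffding's inequality, he stays strictly below it up to time $n-m$ and strictly above it from time $n+m$ on, except with probability $2\sum_{j\ge m}e^{-2\vartheta^2j}\le1/n$. Outside this event, and for $N>n+m$, the element $X_n$ is determined by $X_N$, the position at time~$n$, and $\xi_{n-m+1},\dots,\xi_{n+m}$. Indeed, these data give the switches made between the times $n-m$ and $n+m$, and the hyperplane separates the earlier switches from the later ones. Fano's inequality gives $\Ent(X_n\mid X_N)\le Cm$. The mutual information of $X_n$ and~$X_N$ equals $\Ent(X_N)-\Ent(X_{N-n})$, and its lower limit in~$N$ is at most~$nh$. Thus
\begin{equation}\label{eq:ent}
 \Ent(X_n)\le nh+Cm .
\end{equation}

For $E\in[\lambda/2+\delta,\lambda]$ and $y=X_n$, split $G(o,y;E+i0)=F+F'$ with
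\[
 F:=\int_0^Me^{\tau E}e^{-\tau H}(o,y)\,d\tau,\qquad
 F':=e^{ME}\bigl(e^{-MH}(H-E-i0)^{-1}\bigr)(o,y).
\]
By the Feynman--Kac formula, $\log F$ is a convex decreasing function of~$V$. Furthermore, $e^{-\tau H_0}(o,y)\ge e^{-d\tau}\tau^nA^n(o,y)/n!$. Since $M\ge2(n+1)$, monotonicity gives
\begin{equation}\label{eq:Fbounds}
 \tfrac12(d+1)^{-n-1}\le F\le Me^n,
\end{equation}
and Jensen's inequality gives
\begin{equation}\label{eq:Fmean}
 \E[\log F\mid X]\ge\log\bigl(\tfrac12A^n(o,X_n)(d-\delta)^{-n-1}\bigr).
\end{equation}

The function $e^{-ME}F'$ is the boundary value of the Cauchy transform of a real measure. Its total variation is at most
\[
 \bigl(e^{-MH}(o,o)\,e^{-MH}(y,y)\bigr)^{1/2}\le e^{-MH_0}(o,o)\le C\exp(-cM^{5/7}).
\]
The last step is the continuous time form of the bound $p_j(o,o)\le C\exp(-cj^{\nu/(\nu+2)})$ of \cite{PSC}. This is where $\nu\ge5$ is needed: we have $M^{5/7}\ge\lambda^{-2.46}$, which is much larger than~$n$.

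The boundary values of the Cauchy transform of a measure of total variation~$b$ exceed~$a$ in modulus only on a set of measure at most $Cb/a$, see \cite{Loomis}. By~\eqref{eq:Fbounds}, for each realization the energies with $|F'|>F/2$ therefore have measure at most~$e^{-2n}$. So, outside a non-random set of energies of measure at most $e^{-n}\le e^{-1/\lambda}$,
\[
 \Prob\{|F'|>F/2\}\le e^{-n}.
\]
Let $E$ be regular and outside this set. On the exceptional event we use \eqref{eq:L2}, \eqref{eq:Fbounds} and the Cauchy--Schwarz inequality, and find $a_n(E)\le1-\E\log F$. Now \eqref{eq:Fmean}, \eqref{eq:paths} and~\eqref{eq:ent} yield
\[
 a_n(E)+C_0\le nh+Cm+C\log(2/\lambda)-\frac{n\delta}{2d}<nh,
\]
because $n\delta\ge\lambda^{-1.25}$. By~\eqref{eq:ell}, $\ell(E)<h$. As $0\in\sigma(H_0)$, Proposition~\ref{p:criterion} applies.
\end{proof}

\begin{proof}[Proof of the Corollary]
(i) The simple random walk has positive entropy \cite{KV}, hence positive speed~$v$. Jensen's inequality gives $\beta(t)\ge de^{vt}$. So \eqref{eq:C} holds for small~$t$.

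(ii) Counting only geodesics, we see that $\beta(t)$ is at least $e^t$ times the growth rate. The right side of~\eqref{eq:C} is $e^t\Theta/4+O(1)$. So \eqref{eq:C} holds for large~$t$.

(iii) By \cite{Chou}, $\Gamma$ contains a free semigroup on two generators. Hence it contains one on $2m$ generators $a_1,b_1,\dots,a_m,b_m$. The union of the sets $T_i:=\{a_i,b_ia_i,b_i^2\}$ is a prefix code, so it generates a free semigroup. Let $S$ consist of this union, its inverses, and a fixed symmetric generating set with $k$ elements. The growth rate is at least~$3m$.

Let $U_x$ be the right translation by~$x$, and $A_i:=\sum_{x\in T_i}(U_x+U_x^*)$. The relation $(b_ia_i)a_i^{-1}(b_ia_i)a_i^{-1}(b_i^2)^{-1}=o$ has length five. So the corresponding product of the unitaries $-U_x^{\pm1}$ equals~$-1$. Telescoping gives
\[
 2\|\phi\|\le2\|(1+U_{a_i})\phi\|+2\|(1+U_{b_ia_i})\phi\|+\|(1+U_{b_i^2})\phi\|
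 \le3\langle\phi,(6+A_i)\phi\rangle^{1/2}.
\]
Thus $6-A_i\le12-4/9$, and $\Theta/4\le3m-m/9+k/2$. For large~$m$ we are in case~(ii).
\end{proof}

\end{document}
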